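\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Core}{\mathcal{H}}
\newcommand{\SP}{\textsf{SP}}
\newcommand{\BP}{\textsf{BP}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Unif}{\mathcal{P}_{n,\alpha}}
\newcommand{\Plant}{\mathcal{P}^{\rm plant}_{n,d}}
\newcommand{\asp}{\alpha_{\rm SP}}
\newcommand{\asat}{\alpha_{\rm sat}}

\title{Complete convergence of Survey Propagation and\\ Belief Propagation on random formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

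\begin{document}
\maketitle

\begin{abstract}
We prove that for large $k$, \textsf{Survey Propagation} and \textsf{Belief Propagation} converge on a random $k$-CNF formula, with no planted assignment, at densities up to and beyond the satisfiability threshold. Every message converges, at a geometric rate. \textsf{Survey Propagation} reaches a nontrivial fixed point above an explicit density $(1+o_k(1))2^k\ln k/k$ and the trivial one below it; only a narrow window around this density is excluded. The complexity computed from the fixed point changes sign exactly at the satisfiability threshold. We also prove that \textsf{Belief Propagation} converges and leads to a satisfying assignment on planted 3CNF formulas of large constant density. This answers a question of Feige, Mossel and Vilenchik.
\end{abstract}

\section{Introduction}

A $k$-CNF formula on the variables $x_1,\dots,x_n$ is a set of clauses, each the disjunction of $k$ literals on distinct variables. In the distribution $\Unif$ each of the $2^k\binom nk$ possible clauses is present independently, with the probability that makes the expected number of clauses $\alpha n$. We keep $k$ and the \emph{density} $\alpha$ fixed, and write whp for ``with probability tending to 1 as $n\to\infty$''. For large $k$, Ding, Sly and Sun \cite{DSS} determined the density $\asat=2^k\ln2-O(1)$ at which these formulas stop being satisfiable.

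The value of $\asat$ had been predicted by means of a message passing algorithm, \textsf{Survey Propagation} (\SP) \cite{MPZ,MMZ}. The same algorithm drives very successful heuristics for random 3SAT near the threshold \cite{BMZ}. Its use rests on an experimental observation: on a large random formula the iteration converges, to a fixed point that does not depend on the random starting point. Braunstein, M\'ezard and Zecchina \cite{BMZ} pointed out that there was no proof of convergence. Parisi \cite{Parisi} conjectured that the \SP\ equations of a given instance have a solution, and that it is approximated by the solution on the infinite tree. We prove these statements for large $k$.

We also consider the \emph{planted distribution} $\Plant$. Here one picks an assignment and includes each 3-clause that it satisfies independently with probability $d/n^2$. As a first step towards \SP, Feige, Mossel and Vilenchik \cite{FMV} proved that the simpler \textsf{Warning Propagation} converges on $\Plant$ when $d$ is a large constant.

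\subsection{Survey Propagation and Belief Propagation}

The \emph{factor graph} of a formula $\F$ has an edge $e=(x,C)$ whenever the variable $x$ occurs in the clause $C$. Let $E$ be the set of edges and let $\ell(e)$ be the literal of $x$ in $C$. Every edge carries a message $p_e\in[0,1)$, which estimates the probability that $x$ is unable to satisfy $C$. Put
\[
\eta_e=\prod_{f\text{ at }C,\ f\ne e}p_f,\qquad
S_e=\prod_{g\neq e:\ \ell(g)=\ell(e)}(1-\eta_g),\qquad
U_e=\prod_{g:\ \ell(g)=\neg\ell(e)}(1-\eta_g).
\]
For a parameter $\rho\in[0,1]$ the update rule is
\begin{equation}\label{eq:update}
p_e\ \longleftarrow\ \frac{(1-\rho U_e)S_e}{S_e+U_e-\rho S_eU_e}.
\end{equation}
This is the family of Maneva, Mossel and Wainwright \cite{MMW}. The case $\rho=1$ is \SP, and $\rho=0$ is \textsf{Belief Propagation} (\BP). The algorithm is the following, with no damping or truncation.

\begin{quote}\ttfamily
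1. set all messages to 1/2, or draw them independently and uniformly from (0,1).\\
2. for t = 1,2,...\ apply (\ref{eq:update}) to all edges in parallel.
\end{quote}

We write $p^t$ for the messages after $t$ rounds. Let $\Pi_x^+$ and $\Pi_x^-$ be the products of $1-\eta_g$ over the positive and the negative occurrences of $x$. The \emph{belief} of \BP\ about $x$ is the log-odds $B_x=\ln(\Pi_x^-/\Pi_x^+)$ in favor of TRUE. The \emph{complexity} of a message vector is
\[
\Sigma(p)=\frac1n\sum_x\ln\big(\Pi_x^++\Pi_x^--\Pi_x^+\Pi_x^-\big)-\frac{k-1}{n}\sum_C\ln\Big(1-\prod_{e\text{ at }C}p_e\Big).
\]
At a fixed point of \SP, $e^{n\Sigma}$ is the algorithm's estimate of the number of clusters of satisfying assignments \cite{MMZ}.

Finally, consider the random tree in which each literal of each variable occurs in a Poisson$(k\alpha/2)$ number of child clauses. Let $\mu_t$ be the law of the message sent by the root after $t$ rounds. The sequence $(\mu_t)$ is called \emph{density evolution} \cite{RU}.

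\subsection{Main Results}

Define
\[
\asp=\frac{2^k}{k}\,\min_{y>0}\ y\Big(\frac{2e^y-1}{2e^y-2}\Big)^{k-1}
=\frac{2^k}{k}\big(\ln k+\ln\ln k+1-\ln2+o_k(1)\big).
\]

\begin{thm}\label{thm:main}
There is a constant $k_0$ such that the following holds for $k\ge k_0$, $0<\alpha\le2^k$ and $\F\sim\Unif$. Suppose that $\rho=0$, or that $\rho\in[0,1]$ and $\alpha\ge\asp+2^k/k^2$. Let $\omega=\omega(n)$ tend to infinity arbitrarily slowly.
\begin{enumerate}
\item Whp $p^t$ converges to a fixed point $p^*$ of (\ref{eq:update}), and
\[
\max_{e\in E}|p^t_e-p^*_e|\le e^{-t/\omega}\qquad\text{for all }t\ge\omega\ln n .
\]
\item Whp an independent second run on $\F$, with either initialization, has the same limit $p^*$.
\item The empirical distribution of $(p^*_e)_{e\in E}$ converges weakly, in probability, to $\mu=\lim_t\mu_t$. This law gives mass at least $1-2^{-k}$ to $[\frac12-\frac1k,\frac12+\frac1k]$.
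\end{enumerate}
If instead $\rho=1$ and $\alpha\le\asp-2^k/k^2$, then whp all messages tend to $0$, and they are all below $1/n$ after $O(\ln\ln n)$ rounds.
\end{thm}

Let $\rho=1$. Let $\Pi^\pm$ be the two products at the root of the random tree when the incoming messages have law $\mu$, and let $p_1,\dots,p_k$ be independent with law $\mu$. Put
\[
\Phi(\alpha)=\E\ln(\Pi^++\Pi^--\Pi^+\Pi^-)-(k-1)\alpha\,\E\ln(1-p_1\cdots p_k).
\]
It is proved in \cite{DSS} that for large $k$ the function $\Phi$ is strictly decreasing on $[2^k\ln2-2,\,2^k\ln2]$, and that its zero there is $\asat$.

\begin{cor}\label{cor:complexity}
For $k\ge k_0$ and $\asp+2^k/k^2\le\alpha\le2^k$, the complexity $\Sigma(p^*)$ computed by \SP\ tends to $\Phi(\alpha)$ in probability. Hence for every $\alpha\ne\asat$ in $[2^k\ln2-2,\,2^k\ln2]$, whp $\F$ is satisfiable if and only if $\Sigma(p^*)>0$.
\end{cor}

The authors of \cite{FMV} asked whether their theorem holds for \BP. The obstacle they identified is that \BP\ messages have unbounded strength, so that a few confident but wrong messages might corrupt the whole formula. Our second theorem rules this out.

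\begin{thm}\label{thm:planted}
Let $d$ be a sufficiently large constant, let $\F\sim\Plant$, and start \BP\ with all messages equal to $1/2$. Put $t_0=\lceil20\ln\ln n\rceil$. After $t_0$ rounds, let $\psi$ assign each variable with $|B_x|\ge3^{t_0}$ according to the sign of $B_x$. Then whp:
\begin{enumerate}
\item $\psi$ assigns at least $(1-e^{-\Omega(d)})n$ variables, each its planted value;
\item the formula that remains after substituting $\psi$ can be satisfied in time $O(n)$;
\item if the iteration on $\F$ is continued, every message converges in $[0,1]$.
\end{enumerate}
\end{thm}

Earlier rigorous work mostly lets $n\to\infty$ before $t\to\infty$. In that order of limits the algorithm sees only a tree, and nothing is learned about fixed points on the formula itself. Near $\asat$, the convergence of $\mu_t$ is proved in \cite{DSS}. Coja-Oghlan, M\"uller and Ravelomanana \cite{CMR} showed, in the same order of limits and under a replica symmetry condition, that \BP\ at positive temperature approximates the partition function. Arguments based on worst-case correlation decay reach densities of about $2\ln k/k$ \cite{MS}; see \cite{CCG} for refinements. The \SP\ prediction was recently shown to bound the threshold from above for all $k\ge3$ \cite{AV}. The asymptotics of $\asp$ and the linear stability of the iteration were derived heuristically in \cite{MMZ}. We know of no earlier proof that \SP\ converges to a nontrivial fixed point on random $k$SAT, for any $k$ and $\alpha$. Planted formulas were known to be solvable by spectral methods \cite{Flaxman}, and \BP\ was analyzed on a class of regular planted 3-colorable graphs in \cite{CMV}.

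Theorem \ref{thm:main} concerns the message passing iteration with parallel updates. It does not say that decimation guided by the messages finds a solution. For large $k$ the basic decimation procedures are known to fail well below $\asat$ \cite{CO,Het}. Small $k$, sequential updates, and the window around $\asp$ remain open.

\subsection{Paper's organization}

Section \ref{sec:outline} outlines the proofs. Section \ref{sec:props} collects properties of a random formula. Theorem \ref{thm:main} and Corollary \ref{cor:complexity} are proved in Section \ref{sec:main}, and Theorem \ref{thm:planted} in Section \ref{sec:planted}. One technical proof is postponed to Section \ref{sec:walks}.

\section{Proof Outline}\label{sec:outline}

Near $\asat$ a message has about $k^22^k$ inputs, each with influence about $2^{-k}$. The influences sum to about $k^2$, so the update is not a contraction in the maximum norm. Convergence has to come from cancellation. Suppose for the moment that two false assumptions held.
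\begin{enumerate}
\item All degrees are typical, and all messages stay close to one common value at all times.
\item The factor graph has no short cycles.
\end{enumerate}
Then the Jacobian of the update would be close to a fixed matrix $J^\circ$. Because the formula is a good expander, $(J^\circ)^2$ is close to a matrix of rank one. That matrix describes a common shift of all the messages, which is governed by a recursion in one real variable. The recursion has a stable positive fixed point above $\asp$. So two rounds would contract in $\ell^r$, for any fixed $r\ge2$.

Assumption (a) fails on a linear number of edges, and there a perturbation can be greatly amplified. We show that such edges are rare along \emph{every} long walk. We then put weights on the edges. The weights drop sharply at each atypical step, and recover so slowly at typical steps that the cancellation survives. Short cycles, which violate (b), become separate blocks of the Jacobian and contract by themselves.

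The main difficulty is a circularity. Contraction requires that no new atypical edges ever appear, but the tree approximation controls the messages only for $T\approx\ln n/(100k)$ rounds. Close to $\asp$ the common shift decays so slowly that at time $T$ the increments need not be small in $\ell^r$. We therefore build an artificial trajectory. At time $T+j$ it is essentially the result of $T$ rounds started from \emph{fresh} independent messages of law $\mu_j$. It can be analyzed on the tree, and it obeys the update rule up to an error $n^{-1/1000}$, where the exponent does not depend on $k$. With $r=4000$ this error is small in the weighted $\ell^r$ norm. The true trajectory therefore follows the artificial one on every edge, as in the shadowing lemma of dynamical systems. After $\ln^2n$ rounds the increments are so small that contraction sustains itself.

Theorem \ref{thm:planted} is simpler. On the planted tree \BP\ computes exact posteriors, so a message is rarely both confident and wrong. After $O(\ln\ln n)$ rounds the correct messages on the core of \cite{FMV} outweigh all wrong messages. From then on their log-odds grow exponentially, while wrong log-odds grow at most linearly.

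\section{Properties of a Random $\Unif$ Instance}\label{sec:props}

\subsection{Preliminaries}

In the analysis of $\Unif$, $k$ is large and $n$ is large in terms of all fixed parameters. Constants in $O(\cdot)$ are absolute, and those in $O_k(\cdot)$ may depend on $k,\alpha,\rho$. We call the setting of Theorem \ref{thm:main}(a)--(c) the \emph{main case}, and that of its last sentence the \emph{trivial case}. Set
\begin{gather*}
D=k\alpha/2,\qquad \lambda=k\alpha/2^k\le k,\qquad \Delta=k2^{k+1}\ge4D,\qquad \tau=k^{-12},\\
q=2k^5,\qquad r=4000,\qquad T=\lfloor\ln n/(100k)\rfloor .
\end{gather*}

We use the coordinates $w_e=-\ln(1-p_e)$ and $u_e=-\ln(1-\eta_e)$, and identify a law of $p$ with the corresponding law of $w$. The update (\ref{eq:update}) becomes the map $\Psi$ of $[0,\infty)^E$ given by
\[
\Psi(w)_e=W\Big(\sum_{g\ne e:\ \ell(g)=\ell(e)}u_g,\ \sum_{g:\ \ell(g)=\neg\ell(e)}u_g\Big),\qquad W(y,z)=\ln(e^y+e^z-\rho)-y .
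\]
On $[0,\infty)^2$ all first and second partial derivatives of $W$ have absolute value at most 1. Also $W(y,y)\le\ln2$ and $W(y,z)\le z+\ln2$, and $W(y,z)\le z$ if $\rho=1$. Let $f\ne g$ be edges of one clause, and let $c$ be the product of $p$ over its other $k-2$ edges. Then $u_g=-\ln(1-cp_f)$, and so
\begin{equation}\label{eq:u}
0\le\frac{\partial u_g}{\partial w_f}=\frac{c(1-p_f)}{1-cp_f}\le c,\qquad u_g\le cw_f .
\end{equation}

A \emph{step} $f\to e$ is a pair $f=(y,C')$, $e=(x,C)$ with $x\in C'$, $x\ne y$ and $C\neq C'$. We call $x$ its \emph{pivot}. A \emph{walk} is a sequence of consecutive steps. It traces a non-backtracking walk in the factor graph, and is \emph{simple} if the latter repeats no vertex. The Jacobian $J_{ef}(w)=\partial\Psi(w)_e/\partial w_f$ is supported on steps, and $|J_{ef}|\le c\le1$.

Let
\[
\pi(y)=1-e^{-W(y,y)}=\frac{e^y-\rho}{2e^y-\rho}\le\frac12,\qquad \varphi(y)=D\pi(y)^{k-1}\le\lambda ,
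\]
and let $y_*\le\lambda$ be the largest fixed point of the nondecreasing function $\varphi$.

\begin{lem}\label{lem:scalar}
In the main case $\pi(y_*)\ge\frac12-\frac1{2k}$, and $0\le\varphi'(y)\le1-\frac1{5k}$ for all $y\ge y_*-k^{-2}$. In the trivial case $\varphi(y)\le(1-k^{-2})y$ for all $y\geq0$.
\end{lem}

\begin{proof}
For $\rho=0$ the functions $\pi$ and $\varphi$ are constant. For $\rho=1$ put
\[
\Lambda(y)=y(2\pi(y))^{1-k},\qquad s(y)=\frac{y\varphi'(y)}{\varphi(y)}=\frac{(k-1)ye^y}{(e^y-1)(2e^y-1)} .
\]
Then $\varphi(y)=\lambda y/\Lambda(y)$ and $\Lambda'=(1-s)(2\pi)^{1-k}$. The function $s$ is decreasing, and $(\ln s)'\le-1/2$ on $[2,\infty)$. So $\Lambda$ attains its minimum $\lambda_k=k\asp/2^k$ at the point $\bar y$ where $s=1$. We get $\bar y=\ln k+\ln\ln k-\ln2+o_k(1)$ and $(2\pi(\bar y))^{1-k}=\exp((1+o_k(1))/\bar y)$. This gives the expansion of $\asp$. In the trivial case $\lambda\le\lambda_k-1/k$, and the claim follows.

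Now let $\lambda\ge\lambda_k+1/k$. On $[\bar y,\infty)$ we have $\Lambda'\le(2\pi)^{1-k}\le2$. Hence $y_*\ge\bar y+\frac1{2k}$, and $\pi(y_*)$ is as claimed. Decreasing $\rho$ increases $\pi$, $\varphi$ and $y_*$, and decreases $y\varphi'/\varphi$. Since $\varphi(y)\le\max(y,y_*)$, for every $\rho$ and every $y\ge y_*-k^{-2}$ we obtain
\[
\varphi'(y)\le s(y)(1+k^{-2})\le e^{-1/(4k)+2/k^2}\le1-\tfrac1{5k}.\qedhere
\]
\end{proof}

In the main case let $p_\circ=\pi(y_*)$ and $\gamma=(1-p_\circ)p_\circ^{k-2}\le2^{2-k}$. The partial derivatives of $W$ at $(y_*,y_*)$ are $a_1=-p_\circ$ and $a_2=1-p_\circ$, and
\begin{equation}\label{eq:slope}
\varphi'(y_*)=D(k-1)\gamma(a_1+a_2).
\end{equation}
Suppose that the $k-1$ inputs of $u_g$ are $p_\circ+O(\tau)$, and that $y,z=y_*+O(\tau)$. By (\ref{eq:u}), for $i=1,2$,
\begin{equation}\label{eq:lin}
\Big|\,\partial_iW(y,z)\,\frac{\partial u_g}{\partial w_f}-\gamma a_i\Big|=O(k\tau2^{-k})\le k^{-10}2^{-k}.
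\end{equation}

\subsection{The Recursion on the Tree}

Let $w_t$ have law $\mu_t$, and let $p_t=1-e^{-w_t}$. Let $u$ be the clause message built from $k-1$ independent copies of $w_t$, and let $Y_{t+1}$ be a sum of Poisson$(D)$ independent copies of $u$. Then $w_{t+1}$ is $W$ evaluated at two independent copies of $Y_{t+1}$. All these variables have finite moments. Put $y_t=\E Y_t$. In this subsection $\|\cdot\|_s$ is the $L^s$ norm.

If $N$ is Poisson$(D)$, the $X_i$ are i.i.d.\ and independent of $N$, and $2\le s\le q$, then
\begin{equation}\label{eq:MZ}
\Big\|\sum_{i\le N}X_i-D\,\E X_1\Big\|_s\le k^{O(1)}2^{k/2}\|X_1\|_s .
\end{equation}
This follows from the Marcinkiewicz--Zygmund inequality given $N$, together with $\|N-D\|_s=O(\sqrt{sD}+s)$.

\begin{lem}\label{lem:moments}
There is a constant $t_*$ such that for $t\ge t_*$ we have $\|Y_t-y_t\|_q\le2^{-k/4}$, and hence $\|w_t\|_q\le1$ and $\|p_t\|_q\le\frac12+\frac1k$. In the main case, also $|y_t-y_*|\le\tau/2$ and $\Pr[|Y_t-y_*|>\tau]\le e^{-2k^5}$. In the trivial case $\|w_t\|_q\le\exp(-2^{t-t_*})$.
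\end{lem}

\begin{proof}
Suppose that $\E w_t^2\le2$ and $\E p_t^2\le1/3$, as is true for $t=0$. By (\ref{eq:u}),
\[
{\rm Var}\,Y_{t+1}=D\,\E u^2\le2D\,3^{2-k}\le2^{-k/2}.
\]
So $w_{t+1}$ is within $2^{1-k/4}$ in $L^2$ of $W(y_{t+1},y_{t+1})\le\ln2$, and the supposition holds for $t+1$. Since $0\le u-\eta\le u^2$, we have $|y_{t+1}-D(\E p_t)^{k-1}|\le2^{-k/2}$. Thus
\begin{equation}\label{eq:mean}
|y_1-\lambda|\le2^{-k/5},\qquad |y_{t+1}-\varphi(y_t)|\le2^{-k/5}\quad(t\ge1).
\end{equation}

Next suppose that $\|Y_t-y_t\|_s\le2^{-k/4}$ for all large $t$, and let $s'=s\sqrt k\le q$. As $p_t$ lies in $[0,1]$, we get $\|p_t-\pi(y_t)\|_{s'}\le(2^{1-k/4})^{1/\sqrt k}\le1/k$. By (\ref{eq:u}) and (\ref{eq:MZ}),
\[
\|Y_{t+1}-y_{t+1}\|_{s'}\le k^{O(1)}2^{k/2}\big(\tfrac12+\tfrac1k\big)^{k-2}\|w_t\|_{s'}\le k^{O(1)}2^{-k/2}\big(1+2\|Y_t-y_t\|_{s'}\big).
\]
So the same bound holds in $L^{s'}$ for all large $t$. Ten such steps lead from $s=2$ to $s=q$.

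In the main case, (\ref{eq:mean}) and Lemma \ref{lem:scalar} show that $y_t$ stays above $y_*-k^{-2}$ and that $\limsup|y_t-y_*|\le5k2^{-k/5}$. Markov's inequality gives the tail bound. In the trivial case $\limsup y_t\le k^22^{-k/5}$, so eventually $\|w_t\|_q\le\|Y_t\|_q\le2^{-k/6}$. By (\ref{eq:u}), $u$ is at most the product of its inputs $w$. From then on $\|w_{t+1}\|_q\le4^k\|w_t\|_q^{k-1}\le\|w_t\|_q^2$.
\end{proof}

\begin{lem}\label{lem:tworuns}
Assume the main case. Let each of $\nu,\nu'$ be one of the laws $\mu_i$, for either initialization. Give the edges at depth $t$ of the random tree i.i.d.\ pairs of messages with marginals $\nu,\nu'$, and let $w,w'$ be the two resulting messages at the root. Then
\[
\|w-w'\|_q=O_k\big((1-\tfrac1{6k})^t\big),\qquad\text{and}\qquad \|w-w'\|_q=O_k(2^{-kt/3})\ \text{ if }\nu=\nu'.
\]
\end{lem}

\begin{proof}
Let $Y_j,Y_j'$ be the sums of the two runs at a literal $j$ levels above the bottom, and let $\delta_j=\|Y_j-Y'_j\|_q$. For $j\ge t_*$ Lemma \ref{lem:moments} applies to both runs; in particular $\delta_{t_*}\le1$. Let $u,u'$ be the clause messages of the next level. Change the inputs of the clause one at a time. By (\ref{eq:u}) and independence, $\|u-u'\|_q\le2k(\frac12+\frac1k)^{k-2}\delta_j$. So (\ref{eq:MZ}) gives
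\[
\delta_{j+1}\le D\,|\E(u-u')|+k^{O(1)}2^{-k/2}\delta_j .
\]
If $\nu=\nu'$ the first term vanishes, which proves the second claim.

In general, regard $u$ as a function of the $2(k-1)$ sums below it. Its partial derivatives are bounded by 1. With probability at least $1-e^{-k^5}$ all these sums, in both runs, are within $\tau$ of $y_*$. Then (\ref{eq:lin}) holds on the segment between the runs. By (\ref{eq:slope}) and Cauchy--Schwarz,
\[
D\,|\E(u-u')|\le\varphi'(y_*)\,|\E(Y_j-Y'_j)|+2kD\big(k^{-10}2^{-k}+2e^{-k^5/2}\big)\delta_j .
\]
Lemma \ref{lem:scalar} now gives $\delta_{j+1}\le(1-\frac1{6k})\delta_j$.
\end{proof}

In particular $\mu_t$ converges in the Wasserstein distance for the coordinate $w$, and the limit $\mu$ is the same for both initializations. The last assertion of Theorem \ref{thm:main}(c) follows from Lemmas \ref{lem:scalar} and \ref{lem:moments}.

\subsection{Neighborhoods}

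The distance between two variables is the number of clauses on a shortest path. The \emph{ball} of radius $R$ around $x$ consists of the clauses that contain a variable at distance less than $R$ from $x$, with all their variables. An edge $(x,C)$ is \emph{$R$-acyclic} if no vertex of the factor graph appears twice in its computation tree of depth $R$. That tree is then the ball of radius $R$ around $x$ in $\F-C$. Let $\cT$ be the set of $(2T+1)$-acyclic edges.

\begin{lem}\label{lem:local}
Whp the following hold.
\begin{enumerate}
\item All degrees are at most $\ln n$, $|E|=(1+o(1))2Dn$, and $|E\setminus\cT|\le\sqrt n$.
\item Every ball of radius $5T$ has at most $n^{1/10}$ vertices and at most one cycle.
\item For every variable $x$, at most two edges $(y,C')$ with $x\in C'$, $y\ne x$ lie outside $\cT$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) are standard. A ball grows by a factor of at most $2Dk\le e^k$ per generation in expectation, and $e^{5kT}\le n^{1/20}$. Chernoff's bound controls the degrees and the sizes of the generations. An exploration of at most $n^{1/10}$ vertices closes one cycle with probability $O_k(n^{-4/5})$, and two with probability $O_k(n^{-8/5})$.

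For (c), such an edge outside $\cT$ either lies on the cycle of the ball around $x$, or is a bridge separating that cycle from $x$. There are at most two edges of the first kind and at most one of the second, and the two kinds cannot both occur.
\end{proof}

\begin{lem}\label{lem:compare}
Fix some distinct variables, and one tree formula of depth at most $R$ for each, of total size at most $n^{1/3}$. The probability that the balls of radius $R$ around these variables are disjoint and isomorphic to the given trees is at most twice the corresponding probability for independent random trees. This remains true if $O(\ln n)$ prescribed clauses are excluded from $\F$.
\end{lem}

\begin{proof}
Sum over the embeddings of the forest. A literal with $j$ child clauses contributes a factor of at most $D^j/j!$ for their presence, with all sign patterns equally weighted. For a literal at depth less than $R$, every other clause that contains it and no other variable of the forest must be absent. This contributes $\exp(-D+O_k(n^{-2/3}))$. These sets of clauses are disjoint, and the product of the error factors is $1+o(1)$.
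\end{proof}

All union bounds below are taken on the event of Lemma \ref{lem:local}, so the size restriction in Lemma \ref{lem:compare} is met.

\subsection{The Co-occurrence Matrix}

Call a variable, its literals and its edges \emph{light} if its degree is at most $\Delta$. For distinct light literals let $A_{\ell\ell'}$ be the number of clauses containing both, and let $A_{\ell\ell}=0$. Put $\kappa=D(k-1)/(2n)$. As in \cite{FO}, discarding the high degrees leaves a spectral gap. For a matrix, $\|\cdot\|_s$ denotes the operator norm on $\ell^s$.

\begin{prop}\label{prop:spectral}
Whp $\|A-\kappa\one\one^{\sf T}\|_r\le k^{O(1)}2^{k-k/(2r)}$.
\end{prop}

\begin{proof}
We use a lemma of Bilu and Linial \cite[Lemma 3.3]{BL}. Let $M$ be real and symmetric, with zero diagonal and rows of $\ell^1$ norm at most $b$. If $|\one_S^{\sf T}M\one_{S'}|\le a\sqrt{|S||S'|}$ for all disjoint $S,S'$, then $\|M\|_2=O(a(1+\ln(b/a)))$.

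The diagonal of our matrix is $o(1)$ and may be dropped, and $b=2k\Delta$ bounds its rows. Let $\epsilon=2^{-k/2}$. We verify the hypothesis with $a=2\sqrt\epsilon\,b$. Let $s=|S|\le s'=|S'|$. If $s\le\epsilon s'$ the row bound suffices.

Otherwise fix any disjoint sets of literals of these sizes, light or not, and let $X$ count their co-occurrences. This is a sum of independent variables in $[0,k^2]$, with mean $\kappa ss'+O_k(s/n)\le bss'/(8n)$. Put $z=\sqrt\epsilon\,b\sqrt{ss'}\ge\epsilon bs'$. If $s'\ge\epsilon n$, Bernstein's inequality gives
\[
\Pr[|X-\E X|>z]\le2\exp(-\Omega(2^{k/4}s')).
\]
If $s'<\epsilon n$, then $\E X\le z\sqrt{s'/n}/8$, and
\[
\Pr[X\ge z]\le(e\,\E X/z)^{z/k^2}\le(s'/n)^{2^{k/2}s'} .
\]
There are at most $(2en/s')^{2s'}$ pairs of sets for each $s'$, so the union bound succeeds in both ranges. Hence the $\ell^2$ operator norm is at most $k^{O(1)}2^{3k/4}$. The $\ell^\infty$ operator norm is at most $b$. The Riesz--Thorin theorem finishes the proof.
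\end{proof}

\subsection{Good Steps}

Assume the main case, and let $w^t$ be the messages of the algorithm on $\F$. Define the closed convex set
\[
\cU=\{w\in[0,\infty)^E:\ |w_e-w_e^T|\le\ln^{-2}n\ \text{ for all }e\in\cT\}.
\]
For a step $f\to e$ with a light pivot, put $J^\circ_{ef}=\gamma a_1$ if the pivot has the same sign in the two clauses, and $J^\circ_{ef}=\gamma a_2$ otherwise. All other entries of $J^\circ$ are zero.

\begin{defn}\label{def:good}
A step $f\to e$ is \textbf{good} if its pivot is light and, for every $w\in\cU$,
\[
|J_{ef}(w)|\le2^{3-k},\qquad\text{and}\qquad |J_{ef}(w)-J^\circ_{ef}|\le k^{-10}2^{-k}\ \text{ if }f\in\cT .
\]
The \textbf{price} of a good step is $0$. The price of any other step is $\lceil k^2(2k+\ln\deg x)\rceil$, where $x$ is its pivot. The price of a walk is the sum of the prices of its steps.
\end{defn}

\begin{prop}\label{prop:walks}
For every $\varepsilon>0$ there are constants $m_0$ and $\delta>0$ with the following property. Let $\cS$ be the set of edges on cycles with at most $m_0$ clauses. With probability at least $1-\varepsilon-o(1)$:
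\begin{enumerate}
\item every walk of at most $T$ steps that is simple, or that avoids $\cS$, has price at most $T/10$;
\item $|J_{ef}(w)|\le1-\delta$ for all $e,f\in\cS$ and $w\in\cU$.
\end{enumerate}
\end{prop}

The proof is in Section \ref{sec:walks}.

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:complexity}}\label{sec:main}

Until Section \ref{sec:trivial} we are in the main case. Fix $\varepsilon>0$, and assume the conclusions of Lemma \ref{lem:local} and Propositions \ref{prop:spectral} and \ref{prop:walks}. The theorem follows by letting $\varepsilon\to0$ at the end.

\subsection{A norm in which two rounds contract}

Give each step an integer \emph{cost}. The cost is $0$ if both of its edges are in $\cS$, and $\lceil\sqrt T\rceil$ if exactly one is. A step with no edge in $\cS$ costs $-1$ if it is good, and costs its price otherwise. Let $h(f)\ge0$ be the supremum of the total cost over all walks that start at $f$, including the empty walk.

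We claim that $h\le T$. Cut a walk of $m$ steps that avoids $\cS$ into pieces of at most $T$ steps. By Proposition \ref{prop:walks}(a) its cost is at most
\[
-m+2(m/T+1)T/10=T/5-4m/5 .
\]
By Lemma \ref{lem:local}(b), a walk that leaves $\cS$ makes at least $T$ steps outside $\cS$ before it returns. Such an excursion has negative cost, even with its exit and entry steps. Only the first and last stretches outside $\cS$ remain, so $h\le2T/5+2\lceil\sqrt T\rceil\le T$.

By definition,
\begin{equation}\label{eq:h}
h(e)-h(f)\le-{\rm cost}(f\to e)\le1\qquad\text{for every step }f\to e.
\end{equation}
Define $\|v\|=\big(\sum_f|\exp(h(f)/k^2)\,v_f|^r\big)^{1/r}$. Since $0\le h\le T$ and $r=4000$,
\begin{equation}\label{eq:norms}
\|v\|_\infty\le\|v\|\le n^{1/2000}\|v\|_\infty .
\end{equation}

\begin{prop}\label{prop:contract}
Let $J$ and $J'$ be averages of Jacobians of $\Psi$ at points of $\cU$. In the operator norm of $\|\cdot\|$ we have $\|J\|=O(k^2)$ and $\|J'J\|\le1-\delta'$, where $\delta'=\frac12\min(\delta,\frac1{5k})$.
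\end{prop}

\begin{proof}
For a matrix $M$ put $\widehat M_{ef}=M_{ef}\exp((h(e)-h(f))/k^2)$ if $h(e)-h(f)\le2$, and $\widehat M_{ef}=0$ otherwise. If $M$ is supported on walks of one or two steps, then $\|M\|=\|\widehat M\|_r$ by (\ref{eq:h}). For any $M$, the entries with $h(e)-h(f)=j$ form a direct sum of submatrices of $M$. Hence
\begin{equation}\label{eq:hat}
\|\widehat M\|_r\le\sum_{j\le2}e^{j/k^2}\|M\|_r\le2k^2\|M\|_r .
\end{equation}
We also use Schur's test: if the absolute row sums are at most $b$ and the absolute column sums are at most $b'$, then $\|M\|_r\le b^{1-1/r}(b')^{1/r}$.

\emph{The constant matrix.} Let $K$ be the $0/1$ matrix of pairs of distinct edges in a common clause. Let $G$ be the incidence matrix between edges and light literals, and $P$ the projection on light edges. Let $Q$ be the matrix on light literals with $a_1$ on the diagonal and $a_2$ at complementary pairs. Then
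\[
J^\circ=\gamma\,(GQG^{\sf T}-a_1P)K,\qquad G^{\sf T}KG=A,\qquad Q\one=(a_1+a_2)\one .
\]
Moreover $\|G\|_r\|G^{\sf T}\|_r\le\Delta$, $\|Q\|_r\le1$ and $\|K\|_r\le k$. So $(J^\circ)^2$ equals $\gamma^2GQAQG^{\sf T}K$ up to terms of norm $O(\gamma^2k^2\Delta)$. By Proposition \ref{prop:spectral},
\[
(J^\circ)^2=M_0+M_1,\qquad M_0=\gamma^2(a_1+a_2)^2\kappa\,(G\one)(G\one)^{\sf T}K,\qquad\|M_1\|_r\le k^{O(1)}2^{-k/(2r)} .
\]
By (\ref{eq:slope}) the entries of $M_0$ lie in $[0,\varphi'(y_*)^2/(2Dn)]$. Apply Schur's test to $\widehat M_0$ and (\ref{eq:hat}) to $M_1$. With Lemma \ref{lem:scalar} this gives
\begin{equation}\label{eq:J0}
\|(J^\circ)^2\|\le(1+o(1))e^{2/k^2}\varphi'(y_*)^2+k^{O(1)}2^{-k/(2r)}\le1-\tfrac1{3k}.
\end{equation}
Schur's test also gives $\|J^\circ\|=O(k\Delta\gamma)=O(k^2)$.

\emph{Short cycles.} The steps with exactly one edge in $\cS$ contribute row and column sums of at most $k\ln n\cdot e^{-\sqrt T/k^2}=o(1)$ to $\widehat J$, $\widehat{J'}$ and $\widehat{J^\circ}$. Up to $o(1)$, these matrices are therefore block diagonal, with blocks $\cS$ and $E\setminus\cS$. On the block $\cS$ each row and column of $\widehat J$ has at most one nonzero entry. So this block has norm at most $1-\delta$.

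\emph{The other block.} On $E\setminus\cS$ we split $\widehat J-\widehat{J^\circ}$ into three parts.
\begin{itemize}
\item Good steps with $f\in\cT$ give row and column sums $O(k\Delta k^{-10}2^{-k})=O(k^{-8})$.
\item Good steps with $f\notin\cT$ give column sums $O(k^2)$. By Lemma \ref{lem:local}(c) they give row sums $O(2^{-k})$.
\item Any other step, with pivot $x$, gives an entry of at most $2e^{-2k}/\deg x$, by (\ref{eq:h}). The row and column sums are at most $2ke^{-2k}$.
\end{itemize}
Thus $\widehat J-\widehat{J^\circ}$ has norm $O(k^{-8})$ on this block, and the same holds for $J'$. By (\ref{eq:J0}), the product of the two blocks has norm at most $1-\frac1{3k}+O(k^{-6})\le1-\frac1{5k}$.
\end{proof}

\subsection{An approximate trajectory}

Let $N=\lceil\ln^2n\rceil$ and $\zeta^0=w^0$. For $1\le j\le N$ let $\zeta^j$ be a fresh vector of independent messages of law $\mu_j$. Put $Z^j=\Psi^T(\zeta^j)$, where $\Psi^T$ is the $T$-th iterate. Thus $Z^0=w^T$.

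\begin{lem}\label{lem:Z}
Whp, for all $j$ and all $(T+1)$-acyclic edges $e$,
\[
Z^j_e\le n^{2/q},\qquad|Z^j_e-w^T_e|\le n^{-1/k^3},\qquad|\Psi(Z^j)_e-Z^{j+1}_e|\le n^{-1/450}\quad(j<N).
\]
\end{lem}

\begin{proof}
On the random tree the three quantities have $L^q$ norms at most $1$, $O_k(n^{-1/(600k^2)})$ and $O_k(n^{-(\ln2)/300})$, by Lemmas \ref{lem:moments} and \ref{lem:tworuns}. For the third, note that $\Psi(Z^j)=\Psi^T(\Psi(\zeta^j))$, and that at depth $T$ the entries of both $\Psi(\zeta^j)$ and $\zeta^{j+1}$ have law $\mu_{j+1}$. A random variable exceeds $n^{2/q}$ times its $L^q$ norm with probability at most $n^{-2}$. For each possible edge $(x,C)$, condition on $C\in\F$ and apply Lemma \ref{lem:compare} to $\F-C$. The expected number of violations is $O_k(N/n)$.
\end{proof}

Assume this event too. By Lemma \ref{lem:local}(c) every $u_g$ has an input in $\cT$. So (\ref{eq:u}) gives
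\begin{equation}\label{eq:apriori}
\|\Psi(w)\|_\infty\le\ln2+(n^{2/q}+1)\ln n\le n^{3/q}\qquad\text{for all }w\in\cU .
\end{equation}
Near cycles we have no control of $Z^j$, so there we use the exact update. Define $X^0=w^T$ and
\[
X^{j+1}_e=Z^{j+1}_e\ \text{ if }e\in\cT,\qquad X^{j+1}_e=\Psi(X^j)_e\ \text{ if }e\notin\cT .
\]
All the vectors $X^j$ and $Z^j$ lie in $\cU$.

\begin{lem}\label{lem:residual}
$\|\Psi(X^j)-X^{j+1}\|_\infty\le n^{-1/1000}$ for all $j<N$.
\end{lem}

\begin{proof}
Let $R_j(e)=|\Psi(X^j)_e-Z_e^{j+1}|$, with $R_j=0$ for $j<0$. We must bound $R_j$ on $\cT$. The vectors $X^j$ and $Z^j$ agree on $\cT$, and differ by $R_{j-1}(f)$ at an edge $f\notin\cT$. So for every $(T+1)$-acyclic $e$,
\[
R_j(e)\le n^{-1/450}+\sum_{f\to e,\ f\notin\cT}\ \sup_{w\in\cU}|J_{ef}(w)|\;R_{j-1}(f).
\]
The sum has at most two terms. Starting from $e\in\cT$, iterate this inequality $T$ times. All edges that appear are $(T+1)$-acyclic. We obtain at most $2^T$ walks of $T$ steps. They are simple, so each has at least $0.9T$ good steps. At their far ends $R\le n^{3/q}$, by Lemma \ref{lem:Z} and (\ref{eq:apriori}). Therefore
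\[
R_j(e)\le2^Tn^{-1/450}+2^T\,2^{0.9(3-k)T}\,n^{3/q}\le n^{-1/1000}.\qedhere
\]
\end{proof}

\subsection{Convergence}

We first show by induction on $j\le N$ that $w^{T+j}$ is within $2n^{-1/k^3}$ of $w^T$ on $\cT$, and so lies in $\cU$. Let $v^j=w^{T+j}-X^j$, so that $v^0=0$. If the claim holds up to $j$, then for $i\le j$
\[
v^{i+1}=J_iv^i+\big(\Psi(X^i)-X^{i+1}\big),
\]
where $J_i$ is the average of the Jacobian over a segment in $\cU$. By Lemma \ref{lem:residual} and (\ref{eq:norms}), the last term has norm at most $n^{-1/2000}$. Proposition \ref{prop:contract} gives
\[
\|v^{j+1}\|_\infty\le\|v^{j+1}\|=O(k^2/\delta')\,n^{-1/2000}.
\]
With Lemma \ref{lem:Z} this proves the claim for $j+1$.

Now let $t>T$, and suppose that $w^T,\dots,w^t\in\cU$. Each increment is an averaged Jacobian applied to the previous increment, and $\|w^{T+2}-w^{T+1}\|_\infty\le n^{3/q}$ by (\ref{eq:apriori}). So
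\begin{equation}\label{eq:incr}
\|w^{t+1}-w^t\|\le n(1-\delta')^{(t-T)/2}.
\end{equation}
The sum of these bounds over $t\ge T+N$ is less than $1/n$. By a second induction,
\begin{equation}\label{eq:stay}
|w^t_e-w^T_e|\le3n^{-1/k^3}\qquad\text{for all }t\ge T\text{ and }e\in\cT .
\end{equation}
Thus (\ref{eq:incr}) holds for all $t>T$. The sequence converges to some $w^*\in\cU$, which is a fixed point by continuity, and $\|w^t-w^*\|_\infty\le n^2(1-\delta')^{(t-T)/2}$. Since $\delta'$ is a constant and $p$ is a 1-Lipschitz function of $w$, part (a) follows.

Let $\tilde w^t$ be a second run. The proof of Lemma \ref{lem:Z} shows that whp $|\tilde w^T_e-w^T_e|\le n^{-1/k^3}$ on $\cT$. By (\ref{eq:stay}) for the second run, its limit $\tilde w^*$ lies in the set $\cU$ of the first run. Then $v=w^*-\tilde w^*$ satisfies $v=Jv=J^2v$ for an averaged Jacobian $J$. Hence $v=0$, which is part (b).

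\subsection{The limit and its complexity}

Fix $t$. On the random tree, $w^T$ and $w^t$ arise by $t$ rounds from messages of laws $\mu_{T-t}$ and $\mu_0$. By Lemmas \ref{lem:tworuns} and \ref{lem:compare}, the sum $\sum_{e\in\cT}|w_e^T-w_e^t|$ has expectation $O_k((1-\frac1{6k})^tn)$ on the event of Lemma \ref{lem:local}. On the at most $\sqrt n$ other edges $w^*\le n^{3/q}$, and whp $w^t$ is at most a power of $\ln n$. With (\ref{eq:stay}) we obtain, for every $\xi>0$,
\begin{equation}\label{eq:exchange}
\lim_{t\to\infty}\ \limsup_{n\to\infty}\ \Pr\big[\|w^*-w^t\|_1>\xi n\big]=0 .
\end{equation}
This is the approximation by the tree conjectured in \cite{Parisi}. For fixed $t$ the empirical distribution of $w^t$ tends to $\mu_t$, by the law of large numbers for neighborhoods of bounded radius. This gives part (c).

For Corollary \ref{cor:complexity}, let $y=-\ln\Pi^+_x$ and $z=-\ln\Pi_x^-$. The term of $x$ in $n\Sigma$ is $W(y,z)-z$, which is 1-Lipschitz in each argument. By (\ref{eq:u}) and its analogue for the clause terms, $n\Sigma$ is $2k$-Lipschitz in $w$ for the $\ell^1$ norm. For fixed $t$ the terms of $\Sigma(p^t)$ are local and have bounded second moments. So $\Sigma(p^t)$ tends in probability to the expression defining $\Phi$, with $\mu_t$ in place of $\mu$. By the same Lipschitz bounds, this expression tends to $\Phi(\alpha)$ as $t\to\infty$. Now apply (\ref{eq:exchange}). \qed

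\subsection{The trivial case}\label{sec:trivial}

By Lemma \ref{lem:moments} there is $t=O(\ln\ln n)$ with $\|w_t\|_q\le n^{-3}$. By Lemma \ref{lem:compare} and Markov's inequality, whp $w^t_e\le n^{-2}$ on all of $\cT$. Every $u_g$ has an input in $\cT$, so $\|w^{t+1}\|_\infty\le n^{-2}\ln n$. From then on the bound $\|\Psi(w)\|_\infty\le\|w\|_\infty^{k-1}\ln n$ drives all messages to 0. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:planted}}\label{sec:planted}

Here $k=3$ and $\rho=0$, and constants in $O(\cdot)$ may depend on $d$. By symmetry the planted assignment is all TRUE. A variable \emph{supports} a clause if it gives the only positive literal of the clause. We need the following result from Sections 3.4 and 3.5 of the arXiv version of \cite{FMV}.

\begin{prop}[\cite{FMV}]\label{prop:core}
Whp there is a set $\Core$ of at least $(1-e^{-\Omega(d)})n$ variables, the core, with two properties. Every $x\in\Core$ supports at least $d/4$ clauses whose variables all lie in $\Core$. After $\Core$ is deleted from the factor graph, every component has $O(\ln n)$ variables and at most one cycle.
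\end{prop}

For $e=(x,C)$ let $L_e$ be the log-odds for TRUE expressed by $p_e$. Thus $p_e=1/(1+e^{L_e})$ if $x$ is positive in $C$, and $p_e=1/(1+e^{-L_e})$ otherwise. The update sets $L_e=\sum\pm u_g$, summed over the edges $g\ne e$ at $x$, with the sign of $\ell(g)$. Write $L^-=\max(-L,0)$. If the edges of a clause are $g,f,f'$ and $g$ is at $x$, then
\begin{align}
e^{-u_g}&\le e^{-L_f}+e^{-L_{f'}}&&\text{if $x$ supports the clause,}\label{eq:right}\\
u_g&\le1+L_f^-+L_{f'}^-&&\text{if $x$ is negative in it.}\label{eq:wrong}
\end{align}
The second bound follows from (\ref{eq:u}), because one of $f,f'$ must be positive.

Lemma \ref{lem:compare} holds for the planted model and the planted tree, with the same proof. So do the degree bound and part (c) of Lemma \ref{lem:local}, where $\cT$ now denotes the set of $t_0$-acyclic edges.

\subsection{The first rounds}

In the planted tree a variable has Poisson$(d/2)$ child clauses of each of the seven sign patterns. Let $L_t$ be the message of the root after $t$ rounds. Suppose that the planted values are chosen at random. Given the formula to depth $t$, they are uniform over its satisfying assignments. So $e^{-L_t}$ is the likelihood ratio of the wrong value of the root against the true value. Hence
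\begin{equation}\label{eq:nishimori}
\E e^{-L_t}\le1,\qquad \E e^{-L_t/2}\le1 .
\end{equation}

Call every edge \emph{1-backed}. Call $(x,C)$ \emph{$(t+1)$-backed} if $x$ supports at least four clauses other than $C$ whose two other edges are $t$-backed. Every edge at a core variable is $t$-backed for all $t$. Let $b_t=\E[e^{-L_t/2};\text{ the root is $t$-backed}]$. This is a restricted form of the Bhattacharyya parameter, whose doubly exponential decay is familiar from coding theory \cite{LTZC}.

The variable $L_1$ is $\ln\frac43$ times the difference of independent Poisson variables of means $2d$ and $3d/2$. So $b_1=\exp(-(\frac72-2\sqrt3)d)\le e^{-d/30}$. Next bound the indicator of being $(t+1)$-backed by the number of suitable quadruples of clauses. By the Mecke formula for Poisson processes, the remaining clauses contribute an independent copy of $L_{t+1}$. By (\ref{eq:right}) and (\ref{eq:nishimori}),
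\[
b_{t+1}\le\tfrac1{4!}\big(\tfrac d2\cdot2b_t\big)^4\,\E e^{-L_{t+1}/2}\le(db_t)^4 .
\]
Thus $d^2b_{t+1}\le(d^2b_t)^4$, and $b_t\le\exp(-4^t)$ for large $d$. By Markov's inequality and a union bound, whp every $e\in\cT$ satisfies
\[
L^t_e\ge-2\ln n\ \text{ for all }t\le t_0,\qquad L_e^{t_0}\ge4^{t_0}\ \text{ if $e$ is at a core variable}.
\]

Let $M_t$ be the maximum, over all variables $x$, of the sum of $u_g(w^{t-1})$ over the negative occurrences $g$ of $x$, with $M_0=0$. Then $(L_e^t)^-\le M_t$ for all $e$. At most two inputs of a variable lie outside $\cT$. So (\ref{eq:wrong}) gives $M_{t+1}\le2M_t+5\ln^2n$ for $t\le t_0$. With $t_1=t_0+1$ we get $M_{t_1}\le10\cdot2^{t_0}\ln^2n$.

A core variable supports at least two core clauses whose two other edges are in $\cT$. By (\ref{eq:right}) each of them sends it at least $4^{t_0}-1$. Note that $(3/2)^{t_0}\ge\ln^8n$. So after $t_0$ rounds $B_x\ge3^{t_0}$ on the core and $B_x>-3^{t_0}$ everywhere. This proves (a). In the same way, $L^{t_1}_e\ge3^{t_0}$ for all edges at core variables.

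The formula left by $\psi$ is satisfiable, and each of its components has at most one cycle. Trying both values of one variable on the cycle leaves a forest, which can be solved in linear time. This proves (b).

\subsection{The core is never corrupted}

We claim that $L_e^{t_1+s}\ge2^s3^{t_0}$ for all $s\ge0$ and all edges at core variables. Suppose that this holds up to $s$. By (\ref{eq:wrong}),
\[
(L_e^{t+1})^-\le\ln n+\sum_{f\to e}(L^t_f)^- ,
\]
and for $t_1\le t\le t_1+s$ the edges at core variables contribute nothing. Unroll this inequality back to time $t_1$. Only walks inside one non-core component appear. The component has $O(\ln^2n)$ edges and at most one cycle, so at most two walks of a given length join two given edges. Therefore
\begin{equation}\label{eq:linear}
M_{t_1+s+1}\le\ln n+O(\ln^3n)(M_{t_1}+s\ln n)=O\big((s+1)2^{t_0}\ln^5n\big).
\end{equation}
This is at most $2^s3^{t_0}$. An edge at a core variable receives at least $2^s3^{t_0}-1$ from each of four supported core clauses. The claim follows for $s+1$.

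\subsection{Convergence outside the core}

Now fix the formula and let $t\to\infty$. Constants, including $c>0$, may depend on the formula. By (\ref{eq:linear}), $M_t=O(t)$. Call a message $L_e$ or $u_g$ \emph{hard} if it is eventually at least $c2^t$. Call it \emph{soft} if it tends to a finite limit with error $O(\exp(-c2^t))$. Call it \emph{settled} in either case. Messages from core variables are hard. The update rule and the bound $M_t=O(t)$ give three facts.
\begin{itemize}
\item If all inputs of a message are settled, so is the message. A hard $u_g$ always pushes towards TRUE.
\item If $u_g$ has a hard input on a positive literal, then $u_g$ is soft, whatever its other input.
\item If $L_e$ has a hard input, then $L_e$ is hard, whatever its other inputs.
\end{itemize}
By induction from the leaves, all messages $L_e$ in a tree component are settled. So are all messages directed towards the cycle of a unicyclic component.

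Consider the cycle. Suppose that one of its variables receives a hard message from outside the cycle, or that one of its clauses has a positive third literal with a hard message. Then the induction continues around the cycle in both directions, and its messages are settled.

Otherwise the messages on the cycle are $O(t)$ in absolute value. Replace the inputs to the cycle by their limits. This changes each update of $L$ by at most $\exp(O(t)-c2^t)$, which is summable. The updates are 1-Lipschitz in $L$. So for every $\xi>0$ the true orbit eventually stays within $\xi$ of an orbit of the limiting system.

In the limiting system a variable acts on the vector $(e^L,1)$ by a positive diagonal matrix, and a clause acts by a nonnegative matrix with at most one zero. Fix a variable $x$ on the cycle, with diagonal matrix $\Gamma$, and let $\Theta$ be the product along the rest of the cycle. Then $\Theta$ has at most one zero. In one turn, the two cycle messages entering $x$ are multiplied by $\Theta\Gamma$ and $\Theta^{\sf T}\Gamma$.

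If $\Theta$ has no zero off the diagonal, these matrices are primitive, and both messages have finite limits by the Perron--Frobenius theorem. Otherwise they are triangular, with the same positive diagonal $(a,a')$. One of the two odds then evolves by $z\mapsto(az+b)/a'$, and the reciprocal of the other by $z\mapsto(a'z+b')/a$, where $b,b'>0$. If $a\ne a'$, one log-odds has a finite limit and the other an infinite one. If $a=a'$, they are $\ln t+c_1+o(1)$ and $-\ln t+c_2+o(1)$. The limits and the constants $c_1,c_2$ do not depend on the orbit. So in the true system the two messages, and also the sum of their log-odds, converge in $[-\infty,\infty]$.

Finally consider an edge $e$ directed away from the cycle. Its message $L_e$ is a signed sum of settled terms and one more term. That term is either the sum just considered or a single message $\pm u_g$. It converges in $[-\infty,\infty]$, by induction on the distance from the cycle. If one of the settled terms is hard, so is $L_e$. Otherwise they all have finite limits. In both cases $p_e^t$ converges, which proves (c). \qed

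\section{Proof of Proposition \ref{prop:walks}}\label{sec:walks}

As in the analysis of non-core components in \cite{FMV}, we take a union bound over small subformulas. We make the relevant events independent of the presence of the subformula by defining them with the subformula removed. We work on the event of Lemma \ref{lem:local}.

\subsection{Simple walks}

Fix a possible simple walk $e_0\to\dots\to e_m$ with $m\le T$ and $e_i=(x_i,C_{i+1})$. Condition on the presence of $C_1,\dots,C_{m+1}$, and let $\F'$ be the rest of the formula. Let $V$ be the set of variables of these clauses, so $|V|\le k(T+1)$. For $i\le m$, the $k-2$ variables of $C_i$ other than $x_{i-1},x_i$ are its \emph{side variables}.

Call $y\in V$ \emph{clean} if two conditions hold. First, $y$ lies in only one of the clauses $C_i$, or $y=x_i$ and it lies only in $C_i$ and $C_{i+1}$. Second, its ball of radius $2T+2$ in $\F'$ is a tree, disjoint from the corresponding balls of the other variables in $V$. By Lemma \ref{lem:local}(b), at most two variables of $V$ are not clean, and they lie in $O(1)$ of the clauses $C_i$.

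Let $y$ be clean. For each literal of $y$ and each $t\in\{T-1,T,T+1\}$, consider the sum of $u_g(w^{t-1})$ over the occurrences of that literal in $\F'$. These six sums depend only on the ball of $y$ in $\F'$ and on its initial messages. Call $y$ \emph{typical} if all six are within $\tau$ of $y_*$, and its degree in $\F'$ is at most $\Delta-2$. By Lemma \ref{lem:moments} and the Poisson tail bound, the root of the random tree is atypical with probability at most $e^{-k^5}$.

\begin{lem}\label{lem:typical}
If all variables of $C_i$, and of $C_{i-1}$ when $i\ge2$, are clean and typical, then $e_{i-1}\to e_i$ is good.
\end{lem}

\begin{proof}
The pivot $x_i$ is light. Let $w\in\cU$. The edges from the side variables to $C_i$ lie in $\cT$, so in $w$ they carry $p_\circ+O(\tau)$. Their product is at most $2^{3-k}$. This gives the first bound of Definition \ref{def:good}. It also shows that $C_i$ sends $u=O(2^{-k})$ to $x_i$, whatever the value of $w_{e_{i-1}}$.

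All other inputs of $e_i$ lie in $\cT$, and there are at most $k\ln n$ of them. So the two arguments of $W$ in $\Psi(w)_{e_i}$ differ by $O(2^{-k})+o(1)$ from the sums of $x_i$ at time $T+1$. They are therefore $y_*+O(\tau)$.

Likewise, if $i\ge2$, the side variables of $C_{i-1}$ carry $p_\circ+O(\tau)$ at time $T-1$. So $C_{i-1}$ then sends $O(2^{-k})$ to $x_{i-1}$. For every $i$ it follows that $p^T_{e_{i-1}}=p_\circ+O(\tau)$. If $e_{i-1}\in\cT$ the same holds in $w$, and (\ref{eq:lin}) gives the second bound.
\end{proof}

For clean $y$ put $\beta(y)=0$ if $y$ is typical, and $\beta(y)=12k^3+k^2\ln(\deg_{\F'}y+2)$ otherwise. A clean variable enters the hypothesis of Lemma \ref{lem:typical} for at most three steps. A step with a light pivot has price at most $4k^3$. So the price of the walk is at most
\[
\sum_{y\text{ clean}}\beta(y)+O_k(\ln\ln n).
\]
On the random tree, Cauchy--Schwarz and the moments of the Poisson distribution give
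\[
\E e^{10^4k\beta}\le1+e^{-k^5/2}e^{O(k^4)}\le2 .
\]
For each of the $O_k(T^2)$ choices of the unclean variables, apply Lemma \ref{lem:compare} to the other variables, and then Markov's inequality. The expected number of simple walks with $m$ steps is at most $ne^{k(m+1)}$, and $n\le e^{100k(T+1)}$. So the probability that some simple walk has $\sum\beta(y)>T/60$ is at most
\[
O_k(T^3)\;e^{101k(T+1)}\;2^{k(T+1)}\;e^{-10^4kT/60}=o(1).
\]
Hence whp every simple walk of at most $T$ steps has price at most $T/50$.

\subsection{Cycles}

Apply the same argument to a directed cycle with $m\le T+1$ clauses, with indices taken modulo $m$. Now all variables are clean, by Lemma \ref{lem:local}(b). The expected number of such cycles is at most $e^{km}$. So the probability that for some $m>m_0$ one turn of such a cycle has price above $m/50$ is at most
\[
\sum_{m>m_0}2\,e^{km}\,2^{km}\,e^{-200km}.
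\]
Choose $m_0$ so that this is less than $\varepsilon/2$.

Consider a walk of at most $T$ steps that avoids $\cS$ and is not simple. It lies in a ball with one cycle, and it goes around that cycle. So the cycle has more than $m_0$ and at most $T+1$ clauses. The walk consists of full turns, at most three simple walks, and $O(1)$ further steps. Its price is at most $4T/50+O_k(\ln\ln n)\le T/10$. This proves (a).

Finally, a step with both edges in $\cS$ runs along a cycle with at most $m_0$ clauses. The edges from the side variables of such a cycle to its clauses lie in $\cT$. On the random tree $\E w_T\le1$. By Lemma \ref{lem:compare}, the expected number of these edges with $w^T_e>M$ is at most $\sum_{m\le m_0}2km\,e^{km}/M$. This is less than $\varepsilon/2$ for a suitable constant $M$. If there is no such edge, then for all $w\in\cU$ the product $c$ in (\ref{eq:u}) is at most $1-e^{-M-1}$. This proves (b) with $\delta=e^{-M-1}$. \qed

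\end{document}
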